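\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Soliton resolution for coupled Benjamin--Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution in the energy space, for data of any size, for an explicit open class of systems of Benjamin--Ono equations with any number of components. As $t\to+\infty$, every solution splits into decoupled solitons and a remainder which tends to zero in $L^q(\R)$, $2<q<\infty$, and in $L^2$ to the right of every ray of positive speed. No integrable structure is known for these systems and none is used. The proof rests on a monotonicity formula which requires neither smallness nor closeness to a soliton, and on a Liouville property deduced from it.
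\end{abstract}

\section{Introduction}

We study the system
\begin{equation}\label{BO}
u_t-Hu_{xx}+(u\circ u)_x=0,\qquad (t,x)\in\R\times\R,\quad u(t,x)\in\R^d .
\end{equation}
Here $H$ is the Hilbert transform, with symbol $-i\operatorname{sign}\xi$, and we set $D=H\partial_x=|\partial_x|$. The space $\R^d$ carries a scalar product $a\cdot b$ and a nonzero bilinear product $a\circ b$ such that $(a\circ b)\cdot c$ is symmetric in $a,b,c$. Both are extended bilinearly to $\mathbb C^d$, and we write $a^2=a\circ a$ and $a^3=a^2\cdot a$. The symmetry makes \eqref{BO} Hamiltonian, and smooth solutions conserve
\[
M(u)=\int|u|^2,\qquad E(u)=\int\Big(u\cdot Du-\tfrac23u^3\Big).
\]
For $d=1$, \eqref{BO} is the Benjamin--Ono equation. For $d\geq2$, it is the deep water counterpart of the Gear--Grimshaw system \cite{GG}, for internal modes which share the same linear dispersion.

Our only assumption is the strict form of an inequality known in algebra as Norton's inequality (see \cite{Co}, \cite{Fox}):
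\begin{equation}\label{N}
\kappa(a,b):=a^2\cdot b^2-|a\circ b|^2>0\quad\text{for all linearly independent }a,b\in\R^d.
\end{equation}
It is empty for $d=1$. Since $\kappa(a,b+\tau a)=\kappa(a,b)$, it is a condition on planes, and so it is open. Here are two examples.
\begin{itemize}
\item Let $A=(A_{ij})$ be any symmetric positive definite matrix with positive entries. The system
\[
\partial_tu_i-H\partial_x^2u_i+\partial_x\sum_{j=1}^dA_{ij}u_j^2=0,\qquad 1\le i\le d,
\]
satisfies \eqref{N} for the scalar product defined by $A^{-1}$. Indeed, $\kappa(a,b)=\sum_{i<j}A_{ij}(a_ib_j-a_jb_i)^2$.
\item For $d=2$, a rotation and a change of amplitude reduce every product to
\[
(u_1,u_2)^2=(u_1^2+\alpha u_2^2,\ 2\alpha u_1u_2+\gamma u_2^2).
\]
Then \eqref{N} holds if and only if $0<\alpha<1$, whatever $\gamma$.
\end{itemize}
Under \eqref{N}, $a^2\neq0$ for $a\neq0$, and by compactness there is $\kappa_0>0$ such that
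\begin{equation}\label{k0}
a^2\cdot b^2\geq\kappa_0|a|^2|b|^2\quad\text{for all }a,b\in\R^d.
\end{equation}
Hence the set of idempotents $\cI=\{e\neq0:\ e^2=e\}$ is compact. It is not empty, as one sees by maximizing $a^3$ on the unit sphere. The \emph{solitons} of \eqref{BO} are the solutions
\[
e\,Q_c(x-y-ct),\qquad e\in\cI,\ c>0,\ y\in\R,\qquad Q_c(x)=\frac{2c}{1+c^2x^2}.
\]
They satisfy $DQ_c+cQ_c=Q_c^2$ and
\begin{equation}\label{ME}
M(eQ_c)=2\pi c|e|^2,\qquad E(eQ_c)+\tfrac c2M(eQ_c)=0 .
\end{equation}

We call \emph{solution} a bounded, weakly continuous map $u:\R\to H^{1/2}$ which satisfies \eqref{BO} in the sense of distributions and obeys Kato's smoothing estimate: for some $K$,
\begin{equation}\label{K}
\int_{t_1}^{t_2}\!\!\int_{|x-y|\leq s}|Du|^2\,dx\,dt\leq K(s+t_2-t_1)\qquad(t_1<t_2,\ y\in\R,\ s\geq1).
\end{equation}
Every $u_0\in H^{1/2}$ is the initial value of such a solution, and every distributional solution in $C(\R,H^2)$ belongs to this class (Section \ref{sec:5}). We will not need uniqueness.

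Our main result describes all solutions.

\begin{theorem}[Soliton resolution in the energy space]\label{TH1}\quad\\
Assume \eqref{N} and let $u$ be a solution of \eqref{BO}. There exist $J\in\{0,1,\dots,\infty\}$, $J$ speeds $c_1\geq c_2\geq\dots>0$ with $\sum c_j<\infty$, and functions $\rho_j(t)\in\R$, $e_j(t)\in\cI$, such that
\[
\rho_j(t)/t\to c_j,\qquad \rho_j(t)-\rho_{j+1}(t)\to+\infty\qquad\text{as }t\to+\infty,
\]
and such that $S_j(t)=e_j(t)Q_{c_j}(\cdot-\rho_j(t))$ satisfy the following.
\begin{description}
\item{\rm(a)} If $\beta>0$ is not one of the speeds and $\chi\in C_c^\infty((\beta,\infty))$, then, as $t\to+\infty$,
\[
\Big\|u(t)-\sum_{c_j>\beta}S_j(t)\Big\|_{L^2(x>\beta t)}\to0,\qquad
\Big\|\chi\Big(\frac xt\Big)\Big(u(t)-\sum_{c_j>\beta}S_j(t)\Big)\Big\|_{H^{1/2}}\to0.
\]
\item{\rm(b)} For $2<q<\infty$, taking $n=J$ if $J$ is finite,
\[
\lim_{n\to J}\ \limsup_{t\to+\infty}\Big\|u(t)-\sum_{j\leq n}S_j(t)\Big\|_{L^q(\R)}=0.
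\]
\end{description}
If $\cI$ is finite, the $e_j$ can be taken independent of $t$.
\end{theorem}

Theorem \ref{TH1} is deduced from a rigidity statement. For $c\in\R$ and $f\in H^{1/2}$, set
\[
\cV_c(f)=\int\Big|Df+\tfrac c2f-\tfrac14\big(3f^2-(Hf)^2\big)\Big|^2+\frac12\int\kappa(f,Hf)\ \in[0,+\infty].
\]

\begin{theorem}[Liouville property]\label{TH2}\quad\\
Assume \eqref{N}. Let $c\neq0$ and let $w\not\equiv0$ be a solution of \eqref{BO} such that
$\int_\R\cV_c(w(t))\,dt<\infty$.
Then $c>0$ and $w$ is a soliton of speed $c$.
\end{theorem}

\begin{remark}
The solutions built in Section \ref{sec:5} satisfy $E(u(t))\leq E(u_0)$. By (b), they therefore contain at least one soliton when $E(u_0)<0$. The inequality in \eqref{N} has to be strict: two uncoupled equations have the travelling waves $(Q_c(x-ct),Q_c(x-y-ct))$, whose two bumps never separate.

We do not prove that the speeds $c_j$ are distinct, and we do not describe the radiation beyond its decay. The algebra behind the proof is specific to the dispersion $D$ and to quadratic nonlinearities. It does not cover the dispersions $D^a$ with $a\neq1$.
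\end{remark}

For $d=1$, Kenig and Martel \cite{KM} proved asymptotic stability near solitons, following the scheme of Martel and Merle \cite{MM}: monotonicity of the mass, then a Liouville theorem. They stressed that integrability plays no role in their proof, and they expected local strong convergence in $H^{1/2}$. Large data have since been treated by integrable methods. Gassot, G\'erard and Miller \cite{GGM} obtained soliton resolution for regular and decaying data, together with a description of the radiation, from G\'erard's explicit formula; see \cite{PT} for rough data. Thus the new content of Theorem \ref{TH1} is the case $d\geq2$.

For $d\geq2$, the product is not associative, so that \eqref{BO} cannot be decoupled by a linear change of unknowns. We know of no Lax pair for it, and we expect it to be non-integrable in general. For the corresponding KdV systems, integrability forces the product to be a Jordan product \cite{Sv}, which already excludes $\alpha\neq\frac12$ in the second example above. Without integrability, soliton resolution has been established mainly for critical equations under a symmetry assumption, see e.g.\ \cite{DKM}, \cite{JL}. For non-integrable equations of KdV type, the results known to us concern data close to sums of solitons, data with mass at most or slightly above that of the ground state (see \cite{ZLL}), or defocusing equations \cite{KK}, \cite{CLS}.

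The proof has three ingredients.

(1) In \cite{KM}, the mass to the right of a line is almost monotone provided the solution is small near that line. We show that the localized version of $E+\frac c2M$ is almost monotone to the right of \emph{every} line of speed $c$, for \emph{every} solution. Comparing the motions of mass and energy is Tao's idea \cite{Tao}; it is used for defocusing Benjamin--Ono equations in \cite{KK}, \cite{CLS}. Here the nonlinearity is focusing, and the point is that the flux is still a sum of two nonnegative terms, up to holomorphic terms. For $d=1$, the square in $\cV_c$ is familiar: it comes from applying the Lax operator to the Szeg\H o projection of $f$ (see \cite{Wu}, \cite{GK}). For $d\geq2$, the lack of associativity produces exactly the extra term $\kappa$.

(2) With the arctangent weight of \cite{KM}, all errors are expressed through the holomorphic extension of $u$ along one vertical half-line. For $c\neq0$ and a weight of width $s$, they have size $s^{-3}$ after absorption. This is just enough to show that every asymptotic profile satisfies the assumption of Theorem \ref{TH2}, and then to prove Theorem \ref{TH2}.

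(3) The convergence of the speeds follows from the existence of an asymptotic distribution of velocities, in the spirit of Graf's work on $N$-body scattering \cite{Gr}.

Section \ref{sec:2} contains the monotonicity formula. Theorem \ref{TH2} is proved in Section \ref{sec:3} and Theorem \ref{TH1} in Section \ref{sec:4}. Weak convergence and existence of solutions are treated in Section \ref{sec:5}. Appendix \ref{sec:A} justifies the local conservation laws.

Throughout, \eqref{N} is assumed. Constants may depend on the product, on $K$, on $\sup_t\|u(t)\|_{H^{1/2}}$ and on $c$. They are uniform for $c$ in compact subsets of $\R\setminus\{0\}$.

\section{Monotonicity arguments for arbitrary solutions}\label{sec:2}

\subsection{Local conservation laws}

We write $\hat f(\xi)=\int e^{-ix\xi}f$ and $f^+=f+iHf$. The function $f^+$ extends holomorphically to the upper half-plane by $f^+(z)=\frac1{\pi i}\int\frac{f(x)}{x-z}dx$, so that
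\begin{equation}\label{ext}
|\partial_z^kf^+(y+i\sigma)|\lesssim\min\big(\sigma^{-k-1/2}\|f\|_{L^2},\ \sigma^{-k-1}\|f\|_{L^1}\big).
\end{equation}
For $z=y+is$ with $s\geq1$, set
\[
\varphi_z(x)=\frac\pi2+\arctan\frac{x-y}s,\qquad P_z=\varphi_z'=\im\frac1{x-z},\qquad\langle f\rangle=\frac1\pi\int P_zf .
\]
If $X$ is the sum of a constant and of functions in Hardy spaces of the upper half-plane, then
\begin{equation}\label{poisson}
\int P_zX=\pi X(z),\qquad\int P_z'X=-\pi X'(z).
\end{equation}
Since $\int\varphi_ze^{ix\xi}dx=i\pi e^{iz\xi}/\xi$ for $\xi>0$, we also have
\begin{equation}\label{vertical}
\int\varphi_zX=i\pi\int_s^\infty X(y+i\sigma)\,d\sigma
\end{equation}
for the products $X$ of holomorphic functions which occur below.

For a solution $u$, we set
\[
v=Du-u^2,\qquad\en=u\cdot Du-\tfrac23u^3,
\]
so that $u_t=v_x$. Integrals of $bu\cdot Du$ are understood by duality, and $|\int b\,\en|\lesssim\|b\|_{W^{1,\infty}}$.

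\begin{lemma}[Local conservation laws]\label{LAWS}
Let $u$ be a solution of \eqref{BO}.
\begin{description}
\item{\rm(i)} If $b\in W^{1,\infty}$ and $b''\in H^2$, then
\[
\frac d{dt}\int b|u|^2=-2\int b'\en-\im\int b\,u_x^+\cdot u_x^+ ,
\]
and the last term is bounded by $C\int(1+|\xi|)|\widehat{b''}(\xi)|\,d\xi$. In particular, the mass is conserved and $u\in C(\R,L^2)$.
\item{\rm(ii)} There is a bounded function $F(t)$ such that, for every Lipschitz path $z(t)$ with $\im z\geq1$, the function $\int\varphi_z\en-F$ is locally absolutely continuous and
\[
\frac d{dt}\Big(\int\varphi_z\en-F\Big)=\int(\partial_t\varphi_z)\en-\int P_z\,v\cdot(v+Du)-\int P_z'\,v\cdot Hu+\im\int\varphi_z\,u^+\cdot v_{xx}^+.
\]
If $Du\in L^2_{\rm loc}(\R,L^2(\R))$, then $F=0$.
\end{description}
\end{lemma}

See Appendix \ref{sec:A} for the proof. The function $F$ accounts for energy which a weak solution might receive from $x=+\infty$.

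Applying (i) to a cutoff at scale $Vt$, which is kept fixed on $[0,t]$, we obtain
\begin{equation}\label{tight}
\limsup_{t\to+\infty}\int_{|x|>Vt}|u(t)|^2\leq\frac CV\qquad\text{for all }V>0 .
\end{equation}

\subsection{The monotonicity formula}

Fix $c\in\R$. For each $z$, we normalize the conjugate function of $u$ so that its extension vanishes at $z$:
\[
\mu=\langle Hu\rangle,\qquad h=Hu-\mu,\qquad Z=u+ih,\qquad U=Z(z)=\langle u\rangle\in\R^d .
\]
Note that $h_x=Du$. Without this normalization, the errors below would involve distant low frequencies, which the flux does not control. Define
\[
\ell=Du+\tfrac c2u-\tfrac14(3u^2-h^2),
\]
\[
\Theta_c(t,z)=\int\varphi_z\Big(\en+\tfrac c2|u|^2\Big)-F(t),\qquad
\cD_c(t,z)=\int P_z\Big(|\ell|^2+\tfrac12\kappa(u,h)\Big).
\]
The function $\Theta_c$ is bounded, and $\cD_c\geq0$.

\begin{proposition}\label{MONO}
There exist $s_0,C>0$ with the following property. Along every Lipschitz path $z(t)=y(t)+is(t)$ with $s\geq s_0$, setting $\zeta=z'-c$, we have
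\[
\frac d{dt}\Theta_c(t,z(t))+\cD_c(t,z(t))\leq
\begin{cases}
C\big(|\zeta|^2s^{-1}+s^{-3}\big)&\text{if }c\neq0,\\[3pt]
C\big(|\zeta|^2s^{-1}+|\zeta|^{4/3}s^{-4/3}+s^{-5/2}\big)&\text{if }c=0.
\end{cases}
\]
\end{proposition}

The proof uses three pointwise identities. They follow by expanding both sides with
\[
\re Z^3=u^3-3u\cdot h^2,\qquad\im Z^3=3u^2\cdot h-h^3,\qquad\re(Z^2\cdot Z^2)=|u^2-h^2|^2-4|u\circ h|^2,
\]
and they read
\begin{align}
v\cdot(v+Du)+2c\,\en+\tfrac{c^2}2|u|^2&=2|\ell|^2+\tfrac12\kappa(u,h)-\tfrac13(h^3)_x+\tfrac c6\re Z^3-\tfrac18\re(Z^2\cdot Z^2),\label{id1}\\
v\cdot h&=\tfrac12(|h|^2)_x-\tfrac13h^3-\tfrac13\im Z^3,\label{id2}\\
\en+\tfrac c2|u|^2&=u\cdot\ell+\tfrac1{12}\re Z^3.\label{id3}
\end{align}

We also need to control the low frequencies of $u$ near $y$. Set
\[
\cW=\langle|\ell|^2\rangle,\qquad m=\langle|u|^2\rangle,\qquad\cN^2=|U|^2+s\int_s^\infty|Z'(y+i\sigma)|^2d\sigma .
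\]

\begin{lemma}\label{LOW}
\begin{description}
\item{\rm(i)} $\cN^2\lesssim m\lesssim s^{-1}$, \ $|Z(y+i\sigma)|\lesssim\cN(\sigma/s)^{1/2}$ for $\sigma\geq s$, \ and $|U|^3+|\mu|^3\lesssim\cN/s$.
\item{\rm(ii)} If $c\neq0$, then $\cN\lesssim\cW^{1/2}+s^{-1}$.
\item{\rm(iii)} If $c=0$, then $|U^2|^2\leq4\cW+Cs^{-3}$ and $m^2\lesssim\cW+s^{-3}$.
\end{description}
\end{lemma}

\noindent\emph{Proof of Lemma \ref{LOW}.}
Consider the seminorm given by
\[
\cN(f)^2=|\langle f\rangle|^2+s\int_s^\infty\Big|\frac1\pi\int\frac{f(x)\,dx}{(x-y-i\sigma)^2}\Big|^2d\sigma,
\]
so that $\cN=\cN(u)$. We claim that
\begin{equation}\label{Nb}
\cN(f)^2\lesssim\langle|f|^2\rangle,\qquad\cN(f)\lesssim s^{-1}\|f\|_{L^1},\qquad\cN(Df)\lesssim s^{-3/2}\|f\|_{L^2}.
\end{equation}
The last two bounds follow from \eqref{ext}. For the first one, scale to $z=i$. It is then Hilbert's inequality, since $(1+|x|)/(x^2+\sigma^2)\lesssim1/(|x|+\sigma)$ for $\sigma\geq1$.

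(i) The first estimate follows from \eqref{Nb}, and the second from the Cauchy--Schwarz inequality. Since $Z=u^+-i\mu$, we get $|\mu|\lesssim\cN(\sigma/s)^{1/2}+\sigma^{-1/2}$ for $\sigma\geq s$. The choice $\sigma=Cs^{1/2}/\cN$ gives $|\mu|^2\lesssim\cN s^{-1/2}$. As $|U|+|\mu|\lesssim s^{-1/2}$ and $|U|\leq\cN$, the third estimate follows.

(ii) Write
\[
\tfrac c2u=\ell-Du+\tfrac14\big(3u^2-(Hu)^2\big)+\tfrac14\big(2\mu\circ Hu-\mu^2\big).
\]
The third term is bounded in $L^1$. The last one, call it $g$, satisfies $\langle|g|^2\rangle\lesssim s^{-2}$. We conclude by \eqref{Nb}.

(iii) By \eqref{poisson}, $\langle u^2\rangle-\langle h^2\rangle=U^2$. Hence $\langle\ell\rangle=\langle Du\rangle-\frac12\langle u^2\rangle-\frac14U^2$, where $|\langle Du\rangle|\lesssim s^{-3/2}$. By \eqref{N} and \eqref{k0},
\[
\langle u^2\rangle\cdot U^2\geq\langle|u\circ U|^2\rangle\geq|U^2|^2,\qquad|\langle u^2\rangle|^2\geq\kappa_0m^2.
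\]
Therefore
\[
\tfrac14\kappa_0m^2+\tfrac5{16}|U^2|^2\leq\big|\tfrac12\langle u^2\rangle+\tfrac14U^2\big|^2\leq\tfrac54\cW+Cs^{-3},
\]
which proves (iii).\qed

\medskip

\noindent\emph{Proof of Proposition \ref{MONO}.}
We have $\partial_t\varphi_z=-cP_z-\im\frac\zeta{x-z}$. By \eqref{vertical}, the sum of the last two terms in Lemma \ref{LAWS}(ii) equals
\[
-\int P_z'\,v\cdot h+\pi\re\int_s^\infty Z\cdot(v^+)''\,d\sigma,
\]
because the two contributions of the constant $\mu$ cancel. Here and below, integrands in $d\sigma$ are evaluated at $y+i\sigma$. Lemma \ref{LAWS} thus gives
\begin{align*}
-\frac{d\Theta_c}{dt}&=\int P_z\Big(v\cdot(v+Du)+2c\,\en+\tfrac{c^2}2|u|^2\Big)+\int P_z'\,v\cdot h\\
&\quad-\pi\re\int_s^\infty\Big(Z\cdot(v^+)''-\tfrac c2Z'\cdot Z'\Big)d\sigma+\im\Big(\zeta\int\frac{\en+\frac c2|u|^2}{x-z}\Big).
\end{align*}
Insert \eqref{id1}--\eqref{id3}. The two terms containing $h^3$ cancel after an integration by parts. The holomorphic terms are computed by \eqref{poisson} and by Cauchy's formula, which gives $\int\frac{\re Z^3}{x-z}=\pi i(U^3-i\mu^3)$. We obtain the exact identity
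\begin{equation}\label{exact}
-\frac{d\Theta_c}{dt}=\cD_c+\pi\cW-\frac\pi8|U^2|^2+\mathbf A+\mathbf B,
\end{equation}
where
\begin{align*}
\mathbf A&=\frac{\pi c}6U^3+\pi U^2\cdot\im Z'(z)-\frac12\int P_z''|h|^2-\pi\re\int_s^\infty\Big(Z\cdot(v^+)''-\frac c2Z'\cdot Z'\Big)d\sigma,\\
\mathbf B&=\im\Big(\zeta\int\frac{u\cdot\ell}{x-z}+\frac{\pi i\zeta}{12}(U^3-i\mu^3)\Big).
\end{align*}
By \eqref{ext}, $|Z'(z)|\lesssim s^{-3/2}$ and $|(v^+)''(y+i\sigma)|\lesssim\sigma^{-3}$. Moreover, $|P_z''|\lesssim s^{-2}P_z$, $\langle|h|^2\rangle\lesssim s^{-1}$ and $|x-z|^{-2}=P_z/s$. With Lemma \ref{LOW}(i), this yields
\begin{equation}\label{AB}
|\mathbf A|\lesssim|c|\big(\cN^3+\cN^2s^{-1}\big)+\cN s^{-2}+s^{-3},\qquad
|\mathbf B|\lesssim|\zeta|\big(\cW^{1/2}s^{-1/2}+\cN s^{-1}\big).
\end{equation}

Let $c\neq0$. By Lemma \ref{LOW}(i)--(ii),
\[
|U^2|^2\lesssim\cN^3\lesssim s^{-1/2}\cW+\cN s^{-2},\qquad\cN^2s^{-1}\lesssim s^{-1}\cW+s^{-3},\qquad\cN s^{-2}\lesssim\cW^{1/2}s^{-2}+s^{-3}.
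\]
Also $|\zeta|\cN s^{-1}\lesssim|\zeta|\cW^{1/2}s^{-1}+|\zeta|^2s^{-1}+s^{-3}$. By Young's inequality, for $s\geq s_0$ large,
\[
\tfrac\pi8|U^2|^2+|\mathbf A|+|\mathbf B|\leq\pi\cW+C\big(|\zeta|^2s^{-1}+s^{-3}\big).
\]

Let $c=0$. Then $|\mathbf A|\lesssim s^{-5/2}$, and Lemma \ref{LOW}(iii) gives $\frac\pi8|U^2|^2\leq\frac\pi2\cW+Cs^{-3}$. Since $\cN^4\lesssim m^2\lesssim\cW+s^{-3}$, Young's inequality gives
\[
|\mathbf B|\leq\tfrac\pi2\cW+C\big(|\zeta|^2s^{-1}+|\zeta|^{4/3}s^{-4/3}+s^{-3}\big).
\]
In both cases we conclude by \eqref{exact}.\qed

\subsection{Consequences along rays}

Set $\varepsilon_c(R)=R^{-1}$ if $c\neq0$, and $\varepsilon_0(R)=R^{-7/12}$.

\begin{lemma}\label{RAY}
Let $R\geq s_0$. If $t_n,t_n'\to+\infty$, $y_n/t_n\to c$ and $y_n'/t_n'\to c$, then
\begin{equation}\label{osc}
\limsup_{n\to\infty}\big|\Theta_c(t_n,y_n+iR)-\Theta_c(t_n',y_n'+iR)\big|\leq C\varepsilon_c(R).
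\end{equation}
Moreover, for all $T>0$,
\begin{equation}\label{diss}
\limsup_{n\to\infty}\int_{-T}^T\cD_c(t_n+t,y_n+ct+iR)\,dt\leq
\begin{cases}C(R^{-1}+TR^{-3})&\text{if }c\neq0,\\ C(R^{-7/12}+TR^{-5/2})&\text{if }c=0.\end{cases}
\end{equation}
\end{lemma}

\noindent\emph{Proof of Lemma \ref{RAY}.}
Let $t_1<t_2$ and $y_1,y_2\in\R$. Set $\Delta=t_2-t_1$ and $\delta=|y_2-y_1-c\Delta|$. We join $(t_1,y_1+iR)$ to $(t_2,y_2+iR)$ as follows. The function $y'-c$ is constant on the middle third of $[t_1,t_2]$ and zero elsewhere, and
\[
s=(R^\gamma+\tau)^{1/\gamma}+\delta\tau^2\Delta^{-2},\qquad\tau=\min(t-t_1,t_2-t),
\]
where $\gamma=2$ if $c\neq0$ and $\gamma=\frac74$ if $c=0$. On the middle third, $s\geq\delta/9$ and $|y'-c|=3\delta/\Delta$. A direct computation gives
\[
\int_{t_1}^{t_2}\frac{|\zeta|^2}s\,dt\lesssim R^{1-\gamma}+\frac\delta\Delta,\qquad\int_{t_1}^{t_2}s^{-k}dt\lesssim R^{\gamma-k}\quad(k>\gamma).
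\]
When $c=0$, we also use H\"older's inequality:
\[
\int|\zeta|^{4/3}s^{-4/3}\leq\Big(\int|\zeta|^2s^{-1}\Big)^{2/3}\Big(\int s^{-2}\Big)^{1/3}.
\]
Now fix $(t_1,y_1)$ and let $t_2\to+\infty$ with $y_2/t_2\to c$. Then $\delta/\Delta\to0$, and Proposition \ref{MONO} yields
\[
\limsup\Theta_c(t_2,y_2+iR)\leq\Theta_c(t_1,y_1+iR)+C\varepsilon_c(R).
\]
Since $(t_1,y_1)$ is arbitrary, \eqref{osc} follows. For \eqref{diss}, integrate Proposition \ref{MONO} along a segment on which $\zeta=0$, and apply \eqref{osc} to the two endpoints.\qed

\section{Liouville property}\label{sec:3}

\subsection{The zeros of $\cV_c$}

\begin{lemma}\label{ZERO}
Let $c\neq0$ and let $f\in H^{1/2}\setminus\{0\}$ satisfy $\cV_c(f)=0$. Then $c>0$ and $f=eQ_c(\cdot-y)$ for some $e\in\cI$, $y\in\R$.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{ZERO}.}
Clearly $f\in H^1$. Set $h=Hf$, $Z=f^+$, $\lambda=c/2$ and
\[
\varrho=\tfrac14Z\circ\bar Z=\tfrac14(f^2+h^2),\qquad B=\varrho^+.
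\]
The vanishing of the first term of $\cV_c$ reads $Df+\lambda f=\frac12\re Z^2+\varrho$, that is,
\begin{equation}\label{eig}
-iZ'+\lambda Z=\tfrac12Z^2+B.
\end{equation}
The vanishing of the second term and \eqref{N} show that, for each $x$, $Z(x)$ is a complex multiple of a real vector. Hence
\[
Z^2\circ\bar Z=Z\circ(Z\circ\bar Z)=2Z\circ(B+\bar B).
\]
Using this identity, \eqref{eig} and their conjugates, we find $-4i\varrho'=Z\circ B-\bar Z\circ\bar B$. Keeping the positive frequencies gives $-iB'=\frac12Z\circ B$. Thus $W=B-\lambda Z$ satisfies
\begin{equation}\label{ZW}
-iZ'=\tfrac12Z^2+W,\qquad-iW'+\lambda W=\tfrac12Z\circ W.
\end{equation}
The second equation is a Volterra equation for $\hat W$. It implies
\[
|\xi+\lambda|^2|\hat W(\xi)|^2\lesssim\|Z\|_{L^2}^2\int_0^\xi|\hat W|^2\qquad(\xi>0).
\]
By Gronwall's lemma, $\hat W=0$ on $(0,|\lambda|)$, and $W=0$ if $\lambda>0$.

On $(0,|\lambda|)$ we therefore have $\hat Z=\hat B/\lambda=2\hat\varrho/\lambda$. Since $\varrho\in L^1$, $\hat Z$ has the limit $I=\lambda^{-1}\int f^2\in\R^d$ at $0^+$, and $I\neq0$ by \eqref{k0}. On the same interval, the first equation of \eqref{ZW} gives $4\pi\xi\hat Z=\hat Z*\hat Z$, the convolution being taken for the product $\circ$. Letting $\xi\to0^+$, we find $I^2=4\pi I$. Consequently,
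\[
4\pi\lambda|I|^2=\int f^2\cdot I^2>0
\]
by \eqref{k0}. So $\lambda>0$, $W=0$ and $-iZ'=\frac12Z^2$, that is,
\[
f'=-f\circ h,\qquad h'=\tfrac12(f^2-h^2).
\]

On an interval where $f\neq0$, write $f=pn$ and $h=qn$, with $p,q$ scalar and $n$ a unit vector of class $C^1$. Let $b$ be the component of $n^2$ orthogonal to $n$. The two equations give $n'=-qb$ and $qn'=\frac12(p^2-q^2)b$. Hence $(p^2+q^2)b=0$, so that $b=0$ and $n'=0$. Thus $n$ is a constant multiple of some $e\in\cI$. By uniqueness for the differential equation, $Z=\omega e$ on $\R$, with $\omega$ scalar and $-i\omega'=\frac12\omega^2$.

It follows that $\omega=2i/(x-y+ia)$, and $a>0$ because $Z$ has positive frequencies. This means $f=eQ_{1/a}(\cdot-y)$. Then $B=Z/(2a)$, and $W=0$ gives $1/a=c$.\qed

\subsection{Proof of Theorem \ref{TH2}}

Write $\cV(t)=\cV_c(w(t))$. Since $\|Dw\|_{L^2}^2\lesssim1+\cV$, Lemma \ref{LAWS}(ii) holds for $w$ with $F=0$.

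We first estimate $\Theta_c$. Let $\ell_0=Dw+\frac c2w-\frac14(3w^2-(Hw)^2)$. Then $\|\ell_0\|_{L^2}^2\leq\cV$, and $\frac c2w-\ell_0+Dw$ is bounded in $L^1$. So \eqref{ext} gives
\[
|w^+(y+i\sigma)|\lesssim\cV^{1/2}\sigma^{-1/2}+\sigma^{-1}\qquad(\sigma\geq1).
\]
Identity \eqref{id3} holds for any choice of the constant in $h$. Using it with $h=Hw$, together with \eqref{vertical}, we obtain
\begin{equation}\label{Thb}
|\Theta_c(t,y+iR)|\lesssim\cV(t)^{1/2}+R^{-2}\qquad\text{whenever }\cV(t)\leq1 .
\end{equation}

Fix $\varepsilon>0$. For each $R$, choose $t_\pm$ with $\pm t_\pm\in[\varepsilon R^2,2\varepsilon R^2]$ and
\[
\cV(t_\pm)\leq\frac1{\varepsilon R^2}\int_{|t|\geq\varepsilon R^2}\cV(t)\,dt.
\]
Since $\cV$ is integrable, $\cV(t_\pm)=o(R^{-2})$ as $R\to\infty$. Integrate Proposition \ref{MONO} on $[t_-,t_+]$ along $z=ct+iR$, and multiply by $R$. By \eqref{Thb},
\[
R\int_{t_-}^{t_+}\cD_c(t,ct+iR)\,dt\leq o(1)+C\varepsilon .
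\]
As $R\to\infty$, $RP_{ct+iR}\to1$ locally uniformly and $\mu\to0$ uniformly. Fatou's lemma gives $\int_\R\cV\,dt\leq C\varepsilon$. Since $\varepsilon$ is arbitrary, $\cV=0$ almost everywhere.

By mass conservation, $w(t)\neq0$ for all $t$. Lemma \ref{ZERO} shows that $c>0$ and that, for almost every $t$, $w(t)$ is of the form $eQ_c(\cdot-y)$. For such $t$, $Dw-w^2=-cw$. Hence $w_t=-cw_x$, and $w$ is a soliton of speed $c$.\qed

\section{Proof of soliton resolution -- Theorem \ref{TH1}}\label{sec:4}

In this section, $u$ is a fixed solution of \eqref{BO}.

\subsection{Asymptotic profiles}

\begin{proposition}\label{PROF}
Let $t_n\to+\infty$ and $y_n/t_n\to c\in[-\infty,+\infty]$, and suppose that $u(t_n,y_n+\cdot)\rightharpoonup f$ in $H^{1/2}$. Then either $f=0$, or $0<c<\infty$ and $f=eQ_c(\cdot-y)$ for some $e\in\cI$, $y\in\R$.
\end{proposition}

\noindent\emph{Proof of Proposition \ref{PROF}.}
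If $c=\pm\infty$, then $f=0$ by \eqref{tight}.

\medskip

\noindent\emph{1. The case $0<|c|<\infty$.}
By Lemma \ref{WEAK} below, a subsequence of $u(t_n+t,y_n+x)$ converges to a solution $w$ with $w(0)=f$, and $\cD_c$ is lower semicontinuous under this convergence. By \eqref{diss}, the functional $\cD_c$ of $w$ satisfies
\[
R\int_{-T}^T\cD_c(t,ct+iR)\,dt\leq C+CTR^{-2}.
\]
Letting $R\to\infty$ and then $T\to\infty$, we get $\int_\R\cV_c(w(t))\,dt\leq C$. Theorem \ref{TH2} applies.

\medskip

\noindent\emph{2. The case $c=0$.}
Fix $R\geq s_0$ and $T=R^{3/2}$. Consider the quantities $m(t)$ and $\cW(t)$ associated with $u(t)$ and $z=y_n+iR$. By \eqref{diss},
\begin{equation}\label{W0}
\limsup_{n\to\infty}\int_{t_n}^{t_n+T}\cW\,dt\lesssim R^{-7/12}.
\end{equation}
By Lemma \ref{LAWS}(i), \eqref{id3} and \eqref{poisson},
\[
\pi m'=-2\int P_z'\,u\cdot\ell+\frac\pi2U^2\cdot\re Z'(z)-\pi\im\big(Z'(z)\cdot Z'(z)\big).
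\]
We have $|P_z'|\leq P_z/R$, $|U|^2\leq m\lesssim R^{-1}$ and $|Z'(z)|\lesssim R^{-3/2}$. Lemma \ref{LOW}(iii) gives $m\lesssim\cW^{1/2}+R^{-3/2}$, and therefore
\[
|m'|\lesssim R^{-3/2}\cW^{1/2}+R^{-3}.
\]
It follows that
\[
m(t_n)\leq\frac1T\int_{t_n}^{t_n+T}m\,dt+\int_{t_n}^{t_n+T}|m'|\,dt\lesssim T^{-1/2}\Big(\int_{t_n}^{t_n+T}\cW\,dt\Big)^{1/2}+R^{-3/2}.
\]
By \eqref{W0},
\[
\int_{-R}^R|f|^2\lesssim R\limsup_{n\to\infty} m(t_n)\lesssim R^{1-\frac34-\frac7{24}}+R^{-1/2}\lesssim R^{-1/24}.
\]
Letting $R\to\infty$, we find $f=0$.\qed

\subsection{Asymptotic distribution of velocities}

For $k\in C_c^\infty((0,\infty))$, define
\[
G_k(t)=\int k\Big(\frac xt\Big)|u|^2,\qquad\Psi_k(t)=\int k\Big(\frac xt\Big)\Big(\en+\frac x{2t}|u|^2\Big).
\]

\begin{lemma}\label{VEL}
There is a finite positive measure $\nu$ on $(0,\infty)$ such that, for all $k\in C_c^\infty((0,\infty))$,
\[
G_k(t)\to\int k\,d\nu\qquad\text{and}\qquad\Psi_k(t)\to0\qquad\text{as }t\to+\infty.
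\]
\end{lemma}

\noindent\emph{Proof of Lemma \ref{VEL}.}
Let $g\in C_c^\infty((0,\infty))$ and $\Phi=G_g-2\Psi_{g'}$. With $\eta=x/t$,
\[
\Phi=-2\int\Big(g'(\eta)\,\en+\tfrac12\big(\eta g'(\eta)-g(\eta)\big)|u|^2\Big)dx.
\]
Lemma \ref{LAWS}(i), with the weight $tg(x/t)$, gives
\begin{equation}\label{tG}
(tG_g)'=\Phi+O(1/t).
\end{equation}

Fix $R$ large. The two functions of $x$
\[
\frac1\pi\int g''(c)\,\varphi_{ct+iR}(x)\,dc,\qquad\frac1\pi\int c\,g''(c)\,\varphi_{ct+iR}(x)\,dc
\]
are the convolutions of $g'$ and of $\eta g'-g$ with the Poisson kernel of width $R/t$, evaluated at $\eta=x/t$. As $t\to+\infty$, they differ from $g'(\eta)$ and $\eta g'(\eta)-g(\eta)$ by $o(1)$ in $W^{1,\infty}_x$. Since $\int g''=0$, the function $F$ drops out, and
\[
\Phi(t)=-\frac2\pi\int g''(c)\,\Theta_c(t,ct+iR)\,dc+o(1).
\]
By \eqref{osc} and Fatou's lemma, $\limsup|\Phi(t_n)-\Phi(t_n')|\leq C_g/R$ for any two sequences $t_n,t_n'\to+\infty$. As $R$ is arbitrary, $\Phi$ has a limit. By \eqref{tG}, $G_g$ has the same limit. This defines $\nu$ and shows that $\Psi_{g'}\to0$.

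Finally, let $k\in C_c^\infty((0,\infty))$ and $k_L=L^{-1}k(\cdot/L)$. The function $k-k_L$ has integral zero, so it is of the form $g'$, and $\Psi_k-\Psi_{k_L}\to0$. By \eqref{tight}, $\limsup_{t\to+\infty}|\Psi_{k_L}|\leq C_k/L$. Letting $L\to\infty$ finishes the proof.\qed

\subsection{Conclusion}

\noindent\emph{1. Decomposition along a sequence of times.}
Let $t_n\to+\infty$, let $\chi\in C_c^\infty((0,\infty))$, and set $\chi_n(x)=\chi(x/t_n)$. We pass to subsequences freely. Suppose that we have written
\[
u(t_n)=\sum_{j=1}^Ne_jQ_{c_j}(\cdot-y_n^j)+r_n,
\]
where $N\geq0$, $e_j\in\cI$, $y_n^j/t_n\to c_j\in\operatorname{supp}\chi$, $|y_n^i-y_n^j|\to\infty$ for $i\neq j$, and $r_n(y_n^j+\cdot)\rightharpoonup0$ in $H^{1/2}$. If
\begin{equation}\label{van}
\sup_{y/t_n\in\operatorname{supp}\chi}\|r_n\|_{L^2(y-1,y+1)}\to0
\end{equation}
fails, then $u(t_n)$ has a nonzero weak limit along a new sequence of centers, which diverges from the previous ones. By Proposition \ref{PROF}, this limit is one more soliton profile, and its speed is the limit of the velocity of the centers. By \eqref{ME}, $\sum2\pi c_j|e_j|^2\leq M(u)$. So the process stops, and we may assume \eqref{van}.

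On each interval $I$ of length $2$, $\|r_n\|_{L^3(I)}^3\lesssim\|r_n\|_{L^2(I)}\|r_n\|_{H^{1/2}(I)}^2$. Summing over $I$, we get $\int\chi_n^2|r_n|^3\to0$. The commutator $[D,\chi_n]$ has norm $O(1/t_n)$ on $L^2$. In the expansion of $\Psi_{\chi^2}(t_n)$, the cross terms vanish in the limit by weak convergence, and each soliton contributes zero by \eqref{ME}. Thus
\[
\Psi_{\chi^2}(t_n)=\|D^{1/2}(\chi_nr_n)\|_{L^2}^2+\int\frac x{2t_n}|\chi_nr_n|^2+o(1).
\]
By Lemma \ref{VEL},
\begin{equation}\label{strong}
\|\chi_nr_n\|_{H^{1/2}}\to0 .
\end{equation}

In particular, $\nu=\sum2\pi c_j|e_j|^2\delta_{c_j}$ on $\{\chi\neq0\}$. Hence $\nu$ is purely atomic, and an atom located at $c$ has mass at least $2\pi c\min_\cI|e|^2$. The atoms therefore form a bounded set which can accumulate only at $0$.

Let $\beta>0$ not be an atom. Choose $V$ larger than $\beta$ and than all atoms, and take $\chi=1$ on $[\beta,V]$. By Lemma \ref{VEL} and \eqref{tight}, the mass of $u(t)$ in $\{x>Vt\}$ tends to zero. With \eqref{strong}, this gives
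\begin{equation}\label{seq}
\Big\|u(t_n)-\sum_{c_j>\beta}e_jQ_{c_j}(\cdot-y_n^j)\Big\|_{L^2(x>\beta t_n)}\to0 .
\end{equation}

\medskip

\noindent\emph{2. Proof of (a).}
Call \emph{configuration} a family $(c_j,e_j,y_j)_{1\leq j\leq N}$ in which the $c_j$ are atoms larger than $\beta$, $e_j\in\cI$, $y_1>\dots>y_N$ and $\sum2\pi c_j|e_j|^2\leq M(u)$. Define its error at time $t$ by
\[
\Big\|u(t)-\sum_je_jQ_{c_j}(\cdot-y_j)\Big\|_{L^2(x>\beta t)}+\sum_j\Big|\frac{y_j}t-c_j\Big|+\sum_{j<N}\frac1{y_j-y_{j+1}} .
\]
Every sequence $t_n\to+\infty$ has a subsequence satisfying \eqref{seq}. So we can choose, for each $t$, a configuration $(c_j(t),e_j(t),\rho_j(t))$ whose error tends to zero as $t\to+\infty$.

The profiles $eQ_c$ involved form a compact set of nonzero functions, and the speeds lie in a finite set. Consequently, two configurations with small errors, for two functions which are close in $L^2$, have the same number of terms and the same speeds. Their centers and their idempotents are also close. Since $u\in C(\R,L^2)$, the number $N$ and the speeds $c_j(t)$ are locally constant for large $t$, hence constant. The same holds for the $e_j(t)$ if $\cI$ is finite.

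By the same uniqueness property, the configurations chosen for different values of $\beta$ agree up to $o(1)$ on their common terms. They also agree up to $o(1)$ with those extracted in Step~1. Letting $\beta$ decrease to $0$ defines $J$, $c_j$, $\rho_j$ and $e_j$, with $\sum2\pi c_j|e_j|^2\leq M(u)$. Statement (a) follows from \eqref{seq} and \eqref{strong}.

\medskip

\noindent\emph{3. Proof of (b).}
Let $r^n(t)=u(t)-\sum_{j\leq n}S_j(t)$, and set $c_{J+1}=0$ if $J$ is finite. The solitons decouple and $\sum(c_j+c_j^2)<\infty$. So $\limsup_{t\to+\infty}\|r^n(t)\|_{H^{1/2}}$ is bounded independently of $n$.

Consider a weak limit of translates of $r^n(t)$ as $t\to+\infty$. If the velocity of the centers has a finite positive limit, then by (a) this weak limit is either zero or a soliton profile of speed at most $c_{n+1}$. In all other cases, it is zero by Proposition \ref{PROF}. Hence
\[
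\limsup_{t\to+\infty}\ \sup_{y\in\R}\|r^n(t)\|_{L^2(y-1,y+1)}^2\lesssim c_{n+1}.
\]
Interpolating with the $H^{1/2}$ bound on each unit interval and summing, we obtain, for some $\theta=\theta(q)>0$,
\[
\limsup_{t\to+\infty}\|r^n(t)\|_{L^q}\lesssim c_{n+1}^\theta .
\]
This proves (b), and Theorem \ref{TH1}.\qed

\section{Weak convergence and existence results}\label{sec:5}

\subsection{Weak convergence}

\begin{lemma}\label{WEAK}
Let $(u_n)$ be solutions of \eqref{BO} which are uniformly bounded in $H^{1/2}$ and satisfy \eqref{K} with the same constant. There are a subsequence and a solution $w$, with the same bounds, such that $u_n(t)\rightharpoonup w(t)$ in $H^{1/2}$ for all $t$. Moreover, $\int_{-T}^T\cD_c(t,ct+iR)\,dt$ is lower semicontinuous along this subsequence.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{WEAK}.}
The equation bounds $\partial_tu_n$ in $H^{-3/2}$, so Ascoli's theorem gives the weak convergence for all $t$. By Rellich's theorem and dominated convergence, $u_n\to w$ and $Hu_n\to Hw$ in $L^p_{\rm loc}(\R^2)$ for all $p<\infty$. By \eqref{K}, $Du_n\rightharpoonup Dw$ in $L^2_{\rm loc}(\R^2)$. Thus $w$ solves \eqref{BO} and satisfies \eqref{K}.

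The constants $\mu$ converge for each $t$ and are bounded. Hence $\ell$ converges weakly in $L^2_{\rm loc}(\R^2)$, and $\kappa(u_n,h_n)\geq0$ converges in $L^1_{\rm loc}(\R^2)$. The last statement follows.\qed

\subsection{Existence of solutions}

The construction is the classical one based on Kato smoothing; see \cite{GV} for the scalar case. Let $\Lambda=\Lambda_\varepsilon$ be the convolution with an even, smooth probability density supported in $[-\varepsilon,\varepsilon]$, obtained by rescaling a fixed one.

\begin{proposition}\label{EXIST}
For every $u_0\in H^{1/2}$, there is a solution $u$ of \eqref{BO} such that $u(0)=u_0$ and $E(u(t))\leq E(u_0)$ for all $t$.
\end{proposition}

\noindent\emph{Proof of Proposition \ref{EXIST}.}
Consider the problem
\[
u_t=v_x,\qquad v=Du-\Lambda\big((\Lambda u)^2\big),\qquad u(0)=\Lambda u_0.
\]
The nonlinear term is locally Lipschitz from $L^2$ to every $H^k$, and the mass is conserved. So there is a global smooth solution $u_\varepsilon$. It conserves $\int\en_\varepsilon$, where $\en_\varepsilon=u\cdot Du-\frac23(\Lambda u)^3$. Since $\|f\|_{L^3}^3\lesssim\|f\|_{L^2}^2\|D^{1/2}f\|_{L^2}$, $u_\varepsilon$ is bounded in $H^{1/2}$, uniformly in $t$ and $\varepsilon$.

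For fixed $z$, the computation leading to \eqref{genb} below gives
\[
\frac d{dt}\int\varphi_z\en_\varepsilon=-\int P_z\,v\cdot(v+Du)-\int P_z'\,v\cdot Hu+\im\int\varphi_z\,u^+\cdot v^+_{xx}-2\int v\cdot\partial_x[\varphi_z,\Lambda](\Lambda u)^2 .
\]
The third term is $O(s^{-5/2})$ by \eqref{ext} and \eqref{vertical}. The kernel of $\partial_x[\varphi_z,\Lambda]$ is bounded by $CP_z(x)\varepsilon^{-1}\mathbf 1_{|x-x'|\leq\varepsilon}$. Since $P_z\leq1/s$ and $u_\varepsilon$ is bounded in $L^2\cap L^4$, the Cauchy--Schwarz inequality yields
\[
\frac d{dt}\int\varphi_z\en_\varepsilon+\int P_z|Du_\varepsilon|^2\leq\frac Cs.
\]
Integrating in time gives \eqref{K}, uniformly in $\varepsilon$. We pass to the limit as in Lemma \ref{WEAK}.

The limit conserves mass by Lemma \ref{LAWS}(i). Hence the convergence is strong in $L^2$, and thus in $L^3$, for every $t$. The energy inequality follows.\qed

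\medskip

The same computation without $\Lambda$ shows that distributional solutions in $C(\R,H^2)$ are bounded in $H^{1/2}$ and satisfy \eqref{K}.

\appendix

\section{Appendix}\label{sec:A}

We prove Lemma \ref{LAWS}.

\subsection{Smooth solutions}

Let $u$ be smooth, and recall that $Du=(Hu)_x$. The mass identity follows from $u_t=v_x$, from $u\cdot(u^2)_x=\frac23(u^3)_x$, and from $2u_x\cdot Du=\im(u_x^+\cdot u_x^+)$.

For the energy, write
\[
\frac d{dt}\int b\,\en=2\int b\,v\cdot v_x+\int b\,\big(u\cdot Hv_{xx}-v_x\cdot(Hu)_x\big).
\]
We integrate by parts and use $u\cdot Hv_{xx}+Hu\cdot v_{xx}=\im(u^+\cdot v_{xx}^+)$. This gives
\begin{equation}\label{genb}
\frac d{dt}\int b\,\en=-\int b'\,v\cdot(v+Du)-\int b''\,v\cdot Hu+\im\int b\,u^+\cdot v_{xx}^+ .
\end{equation}

Let $X$ be either $u_x^+\cdot u_x^+$ or $u^+\cdot v^+_{xx}$. Its Fourier transform is supported in $[0,\infty)$ and is given by a convolution over $[0,\xi]$. Hence $|\hat X(\xi)|\lesssim\xi^2(1+\xi)$, with a constant depending only on $\|u\|_{H^{1/2}}$. So $\int bX=\frac1{2\pi}\int_0^\infty\hat X(\xi)\hat b(-\xi)\,d\xi$ makes sense for $u\in H^{1/2}$, and
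\begin{equation}\label{Xb}
\Big|\int bX\Big|\lesssim\int(1+|\xi|)|\widehat{b''}(\xi)|\,d\xi\lesssim\|b''\|_{H^2}.
\end{equation}

\subsection{Weak solutions}

We argue by mollification, as in \cite{CET}. The function $u_\varepsilon=\Lambda u$ satisfies
\[
\partial_tu_\varepsilon=\partial_x\Lambda v,\qquad\Lambda v=Du_\varepsilon-u_\varepsilon^2-r_\varepsilon,\qquad r_\varepsilon=\Lambda(u^2)-u_\varepsilon^2.
\]
If $\delta_yu=u(\cdot-y)-u$, then $\|r_\varepsilon\|_{L^2}\lesssim\sup_{|y|\leq\varepsilon}\|\delta_yu\|_{L^4}^2$, and this bound is local in $x$. By the embedding $H^{1/4}\subset L^4$ and interpolation,
\begin{equation}\label{incr}
\|\delta_yf\|_{L^4}^2\lesssim\min\big(|y|^{1/2}\|f\|_{H^{1/2}}^2,\ |y|\,\|f\|_{H^{1/2}}\|f\|_{H^1}\big).
\end{equation}

In the mass identity for $u_\varepsilon$, the extra term is $2\int(bu_\varepsilon)_x\cdot r_\varepsilon$. It is $O(\varepsilon^{1/2}\|u_\varepsilon\|_{H^1})$, so it is bounded and tends to zero for each $t$. This proves (i).

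Next, let $b\in C_c^\infty$. In \eqref{genb} for $u_\varepsilon$, with $\Lambda v$ in place of $v$, the extra term is $2\int b\,r_\varepsilon\cdot\partial_x\Lambda v$. By \eqref{K}, $u\in L^2_{\rm loc}(\R,H^1_{\rm loc})$ and $v\in L^2_{\rm loc}(\R^2)$. Let $\chi$ be a cutoff equal to $1$ near the support of $b$. By \eqref{incr}, the extra term is bounded by
\[
C\|\chi u\|_{H^1}\ \varepsilon\|\partial_x\Lambda(\chi v)\|_{L^2}.
\]
This tends to zero for almost every $t$, and it is dominated by $C\|\chi u\|_{H^1}\|\chi v\|_{L^2}\in L^1_{\rm loc}(dt)$. So \eqref{genb} holds for $u$, in integrated form between any two times. If $b$ depends on $t$, one adds the term $\int b_t\,\en$.

\subsection{Removing the cutoff}

Take $b=\varphi_{z(t)}\chi_L$, where $\chi_L=\chi(x/L)$, $\chi=1$ on $[-1,1]$ and $\operatorname{supp}\chi\subset[-2,2]$. Locally uniformly in $t$, as $L\to\infty$,
\[
b'=P_z\chi_L+\pi\mathbf 1_{x>0}\chi_L'+O(L^{-2})\mathbf 1_{|x|\leq2L},\qquad b''\to P_z'\ \text{ in }H^2,
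\]
and $b''-P_z'\chi_L=O(L^{-2})\mathbf 1_{|x|\leq2L}$. Set
\[
F_L(t)=-\pi\int_0^t\!\int_{x>0}\chi_L'\,v\cdot(v+Du)\,dx\,dt' .
\]
By \eqref{K}, $|F_L(t)|\lesssim1+|t|/L$.

The terms in $O(L^{-2})$ contribute $O(1/L)$ on bounded time intervals, again by \eqref{K}. Summing \eqref{K} over dyadic regions shows that $\int P_z|Du|^2$ is locally integrable in time. Together with \eqref{Xb}, this shows that every term in the time integral of \eqref{genb}, other than $F_L$, converges to the corresponding term of (ii).

Hence $F_L(t)$ converges for every $t$. Its limit $F(t)$ is bounded and does not depend on the path. If $Du\in L^2_{\rm loc}(\R,L^2(\R))$, then $F_L(t)=O(1/L)$, so $F=0$. This proves (ii).\qed

\begin{thebibliography}{99}

\bibitem{CLS} L. Campos, F. Linares and T. S. R. Santos, Large data scattering for the defocusing $k$-dispersion generalized Benjamin--Ono equation in the energy space, arXiv:2606.06463.

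\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994).

\bibitem{Co} J. H. Conway, A simple construction for the Fischer--Griess monster group, Invent. Math. 79 (1985).

\bibitem{DKM} T. Duyckaerts, C. E. Kenig and F. Merle, Classification of the radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).

\bibitem{Fox} D. J. F. Fox, Sectional nonassociativity of metrized algebras, arXiv preprint (2022).

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, A proof of the soliton resolution conjecture for the Benjamin--Ono equation, arXiv:2601.10488.

\bibitem{GG} J. A. Gear and R. Grimshaw, Weak and strong interactions between internal solitary waves, Stud. Appl. Math. 70 (1984).

\bibitem{GK} P. G\'erard and T. Kappeler, On the integrability of the Benjamin--Ono equation on the torus, Comm. Pure Appl. Math. 74 (2021).

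\bibitem{GV} J. Ginibre and G. Velo, Smoothing properties and existence of solutions for the generalized Benjamin--Ono equation, J. Differential Equations 93 (1991).

\bibitem{Gr} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).

\bibitem{JL} J. Jendrej and A. Lawrie, Soliton resolution for energy-critical wave maps in the equivariant case, J. Amer. Math. Soc. 38 (2025).

\bibitem{KM} C. E. Kenig and Y. Martel, Asymptotic stability of solitons for the Benjamin--Ono equation, Rev. Mat. Iberoam. 25 (2009).

\bibitem{KK} K. Kim and S. Kwon, Scattering for defocusing generalized Benjamin--Ono equation in the energy space $H^{1/2}(\R)$, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal. 157 (2001).

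\bibitem{PT} H.-Y. Pan and S.-F. Tian, Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space, arXiv:2605.25327.

\bibitem{Sv} S. I. Svinolupov, Jordan algebras and generalized Korteweg--de Vries equations, Theoret. and Math. Phys. 87 (1991).

\bibitem{Tao} T. Tao, Two remarks on the generalised Korteweg--de Vries equation, Discrete Contin. Dyn. Syst. 18 (2007).

\bibitem{Wu} Y. Wu, Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator, SIAM J. Math. Anal. 48 (2016).

\bibitem{ZLL} L. Zhang, B. Liu and X. Li, Dynamics at and below the ground-state mass for the focusing mass-critical gKdV equation, arXiv:2612.38846.

\end{thebibliography}

\end{document}
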